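\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\bx{\mathbf x}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Failure of finite determinacy, stabilizability and decidability along singular curves of analytic distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Singular curves of analytic distributions are known to be tame in dimension $3$. We show that in higher dimension the local behavior at a singular curve escapes finite description, already for straight lines of corank one in polynomial structures. We give a small-time locally controllable polynomial system in $\R^6$ whose reachable sets contain only exponentially small balls around the origin, and which loses its controllability under perturbations of arbitrarily high order. This answers in the negative two questions raised by Agrachev in 1999. We then give a small-time locally controllable polynomial system which no continuous time-varying feedback stabilizes, answering a question of Coron. Finally, we prove that no algorithm decides whether a polynomial system is small-time locally controllable, or whether a given line is a geodesic of a polynomial sub-Riemannian structure.
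\end{abstract}

\section{Introduction}

Let $\Delta$ be a totally nonholonomic distribution on a connected manifold $M$. A Lipschitz path is \emph{horizontal} if it is tangent to $\Delta$ at almost every time. The \emph{end-point mapping} sends a horizontal path with a prescribed starting point to its final point. Its critical points are the \emph{singular} horizontal paths, and the \emph{corank} of such a path is the codimension of the image of the differential.

Two local questions can be asked about a horizontal path. Do the nearby paths reach a full neighborhood of its final point? Do its short arcs minimize the length, for a given metric on $\Delta$? For nonsingular arcs, the answers come from the implicit function theorem and the geodesic equation. For singular ones it is necessary to examine derivatives of higher order, and nothing says in advance how many.

In the analytic category one may expect that finitely many suffice. Strong evidence of tameness comes from dimension $3$, where Belotto da Silva, Figalli, Parusi\'nski and Rifford \cite{BFPR} proved that the points reached from a given one by singular paths of bounded length form a semianalytic curve, and that singular minimizing geodesics are $C^1$ and piecewise analytic. It is now known that minimizing geodesics need not be smooth \cite{Chitour,CLN}, and that the Sard conjecture fails for smooth distributions \cite{LRT}. These examples leave the above expectation intact, since the geodesics in question are semialgebraic and the construction of \cite{LRT} uses flat functions. In this paper we show that the expectation is false in higher dimension, for both questions.\\

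The first question is best stated in the language of control theory. Consider an analytic system
\begin{equation}\label{eq:system}
\dot x=f_0(x)+\sum_{i=1}^m u_if_i(x),\qquad x\in\R^n,\qquad f_0(0)=0,
\end{equation}
with $f_1,\dots,f_m$ pointwise independent. The vector fields $\partial_t+f_0,f_1,\dots,f_m$ span a distribution on $\R\times\R^n$. The line $t\mapsto(t,0)$ is horizontal, and it is singular exactly when the linearization of \eqref{eq:system} at the origin is not controllable. Controls which are small in $L^\infty$ describe the horizontal paths close to this line in the Lipschitz topology.

The system is called \emph{small-time locally controllable} (STLC) if, for all $T,\epsilon>0$, any two points close enough to the origin can be joined in time $T$ by a control with $|u|\le\epsilon$. Thus STLC expresses the openness of the end-point mapping at arbitrarily short arcs of the line. We denote by $\mathcal A_T$ the set of points reachable from the origin in time at most $T$ with $|u|\le1$. The following problems were posed by Agrachev \cite{Agrachev}.\\

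\noindent{\bf Finite Determinacy Problem.} {\em Given an analytic STLC system, is there $N$ such that every analytic system with the same Taylor polynomials of order $N$ at the origin is STLC?}\\

\noindent{\bf Polynomial Growth Problem.} {\em Given an analytic STLC system, is there $N$ such that $\mathcal A_T$ contains the ball of radius $T^N$ around the origin for all small $T$?}\\

The classical sufficient conditions for controllability, such as those of \cite{Sussmann,AG}, involve finitely many Lie brackets. If a bounded number of switchings suffices, then polynomial growth follows from subanalytic geometry, but Kawski \cite{Kawski88} showed that there may be no such bound. Jafarpour \cite{Jafarpour} proved that polynomial growth implies finite determinacy. Our first result settles both problems.

\begin{theorem}\label{THMjet}
The system in $\R^6$ given by
\begin{equation}\label{eq:ex1}
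\begin{gathered}
\dot a=u_1,\qquad \dot b=u_2,\qquad \dot q=u_3,\qquad \dot v=y,\qquad \dot y=u_4,\\
\dot z=b^2(a^2y+v)^2-q^2(b^2-a^2)v^2
\end{gathered}
\end{equation}
is STLC and has the following properties:
\begin{itemize}
\item[(i)] For every $T\le1/22$, the set $\mathcal A_T$ is contained in $\{z\ge-e^{-1/(11T)}\}$.
\item[(ii)] For every integer $N\ge2$, the system obtained by adding $a^{2N}v^2$ to $\dot z$ satisfies $\mathcal A_T\subset\{z\ge0\}$ for all small $T$. In particular it is not STLC.
\end{itemize}
\end{theorem}

Agrachev's formulation uses finite families of vector fields. Theorem \ref{THMjet} covers it as well, see Appendix \ref{APPfamilies}.

A second form of tameness is the possibility of choosing the controls continuously. We call \emph{stabilizing feedback} a continuous map $K:[0,\infty)\times\R^n\to\R^m$, with $K(t,0)=0$, which has the following property. For every $\epsilon>0$ there is $\delta>0$ such that the maximal solutions of \eqref{eq:system} with $u=K(t,x)$ and $|x(0)|\le\delta$ are defined on $[0,\infty)$, are bounded by $\epsilon$, and tend to $0$ uniformly as $t\to\infty$. Uniqueness of solutions is not assumed. If $K$ is periodic in time, this is the usual local asymptotic stability (see Appendix \ref{APPfunnel}).

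Brockett \cite{Brockett} showed that a controllable system may have no stabilizing feedback independent of time. Coron proved that periodic ones exist for controllable systems without drift \cite{Coron92}. He also proved their existence, in dimension at least $4$ and under a rank condition, when the system can be steered to the origin in small time by controls depending continuously on the initial point \cite{Coron95}. This covers the classical sufficient conditions for STLC, and led him to ask whether such controls exist for every analytic STLC system (see \cite[Section 11.2]{CoronBook}). A positive answer would solve the following problem.\\

\noindent{\bf Stabilization Problem.} {\em Does every analytic STLC system admit a continuous time-varying stabilizing feedback?}\\

Discontinuous feedbacks, with solutions understood in a sampled sense, always exist \cite{CLSS}. Continuous ones do not.

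\begin{theorem}\label{THMstab}
There is a polynomial STLC system in $\R^{11}$ which admits no stabilizing feedback, periodic or not.
\end{theorem}

After Theorem \ref{THMjet}, one could still hope for a criterion valid for polynomial systems, since these are given by finitely many coefficients. Deciding controllability was shown to be NP-hard by Sontag \cite{Sontag} and Kawski \cite{Kawski90}. We prove that it is impossible. Let $(E_\nu)_{\nu\in\N}$ be the standard list of the recursively enumerable subsets of $\N$ (see Appendix \ref{APPdioph}).

\begin{theorem}\label{THMdec}
There is a system \eqref{eq:system} depending on a parameter $\nu\in\N$, whose vector fields are polynomials in $(x,\nu)$ with integer coefficients, which is STLC if and only if $E_\nu$ is infinite. In particular, among polynomial systems with integer coefficients, neither the STLC ones nor the others form a recursively enumerable set.
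\end{theorem}

So no effective list of sufficient conditions, each verifiable by a finite computation, can be complete, and the same is true of lists of obstructions.

We now turn to the second question. Necessary conditions for the minimality of singular paths are known at order two \cite{AS} and at higher orders \cite{BMS}. Sufficient conditions are known under nondegeneracy assumptions \cite{Montgomery,LS,AS,Boarotto}. Our last result shows that no algorithm can close the gap between them.

\begin{theorem}\label{THMmin}
There are vector fields $X^0,\dots,X^l$ on some $\R^n$, polynomial in $(x,\nu)$ with integer coefficients, with the following properties. For every $\nu\in\N$ they are an orthonormal frame of a sub-Riemannian structure for which the first coordinate axis is a singular horizontal curve of corank one. Moreover:
\begin{itemize}
\item[(i)] If $E_\nu$ is empty, then all sufficiently short segments of the axis are length minimizing.
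\item[(ii)] If $E_\nu$ is not empty, then no nontrivial segment of the axis is length minimizing.
\end{itemize}
In particular, it is undecidable whether the axis is a geodesic.
\end{theorem}

All our examples consist of a controllable linear system and one more coordinate $z$. The derivative of $z$ contains a sum of squares, which forces the relevant trajectories to follow a prescribed differential equation very closely. This equation is singularly perturbed, and its small parameter is one of the coordinates, frozen at a value chosen by the controller. In Theorem \ref{THMjet} this produces an exponential decay. In the other theorems it produces a rotation whose number of turns is an integer. In both cases the paths along which the squares vanish reach a set which is not semianalytic, in contrast with \cite{BFPR}.

Several ingredients are borrowed. Constraining a path through the integral of a square goes back to Montgomery \cite{Montgomery} and to Liu and Sussmann \cite{LS}, and it is also the basis of \cite{Chitour}. Lemma \ref{lem:monotone} is a higher-order version of the estimate of Liu and Sussmann. The competition between a square and a negative term is familiar from examples such as \cite{Kawski88}. Encoding integers by oscillating functions is an idea of Richardson \cite{Richardson}.

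Our examples have at least four controls. We do not treat scalar controls, which correspond to distributions of rank two, and we have not tried to minimize dimensions or degrees.\\

Section \ref{SECmodel} introduces the class of systems we use and a criterion for their controllability. Theorems \ref{THMjet} and \ref{THMstab} are proved in Sections \ref{SECjet} and \ref{SECstab}. Section \ref{SECdioph} attaches a family of paths to a Diophantine equation and deduces Theorems \ref{THMdec} and \ref{THMmin}. Three appendices record the standard facts that we need.\\

{\bf From now on, controls are measured in the maximum norm and all other vectors in the Euclidean norm, and $\C$ is identified with $\R^2$.}

\section{Singular lines of corank one}\label{SECmodel}

We work with systems of the form
\begin{equation}\label{eq:model}
\dot\bx=A\bx+Bu,\qquad \dot z=F(\bx,z),\qquad (\bx,z)\in\R^{n-1}\times\R,
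\end{equation}
where the pair $(A,B)$ is controllable and $F$ is a polynomial vanishing to second order at the origin. The linearization is obtained by replacing $F$ with $0$. Hence the line $t\mapsto(t,0)$ is singular of corank one.

We call \emph{loop} a control on $[0,T]$ which steers the origin to a point $(0,z)$, and we call $z$ its \emph{displacement}.

\begin{lemma}[Controllability from loops]\label{lem:loops}
Suppose that for all $T,\epsilon>0$ there are loops $u_-$ and $u_+$ on $[0,T]$, bounded by $\epsilon$, with displacements $z_-<0<z_+$. Then \eqref{eq:model} is STLC.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:loops}]
Fix $T$. We may take $\epsilon$ so small that all trajectories starting near the origin with $|u|\le2\epsilon$ exist on $[0,T]$. Since $(A,B)$ is controllable, there is a bounded control $U(\bx_0,\bx_1)$, linear in $(\bx_0,\bx_1)$, which steers the linear part from $\bx_0$ to $\bx_1$. The same is then true of
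$$
u_\theta:=(1-\theta)u_-+\theta u_++U(\bx_0,\bx_1),\qquad\theta\in[0,1].
$$
Let $(\bx_0,z_0)$ and $(\bx_1,z_1)$ be close to the origin. Then $|u_\theta|\le2\epsilon$. The value $z(T)$ reached from $(\bx_0,z_0)$ is continuous in $\theta$, close to $z_-$ for $\theta=0$, and close to $z_+$ for $\theta=1$. So it equals $z_1$ for some $\theta$.
\end{proof}

\section{Proof of Theorem \ref{THMjet}}\label{SECjet}

We set $r:=a^2y+v$, so that $\dot z=b^2r^2-q^2(b^2-a^2)v^2$. The coordinate $b$ acts as a switch: while it is nonzero, the first term penalizes any deviation from the equation $a^2\dot v=-v$. The second term can be negative only when $|b|>|a|$. By that time the switch has been on for much longer than $a^2$, and $v$ has decayed.

\subsection{Controllability}

Fix $T,\epsilon>0$. A small loop with $a=q=0$ and $bv\not\equiv0$ has positive displacement. To get a negative one, divide $[0,T]$ into six equal intervals. Choose $\alpha>0$ small, and then $\lambda>0$ much smaller.

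On the first interval we move $a$ from $0$ to $\alpha$. On the second we steer $(v,y)$ to $(\lambda,-\lambda/\alpha^2)$. On the next three we keep $a=\alpha$ and
$$
v(t)=\lambda e^{-(t-T/3)/\alpha^2},
$$
so that $r=0$. Meanwhile, we raise $b$ from $0$ to $2\alpha$ on the third interval, let $q$ make a small excursion from $0$ to $0$ on the fourth, and bring $b$ back to $0$ on the fifth. On the last interval we steer $(a,v,y)$ to the origin.

For suitable $\alpha$ and $\lambda$ the control is bounded by $\epsilon$. We have $\dot z=-3\alpha^2q^2v^2$ on the fourth interval and $\dot z=0$ on the others. The displacement is therefore negative, and Lemma \ref{lem:loops} applies.

\subsection{A weighted estimate}

\begin{lemma}[Flatness of the negative term]\label{lem:flat}
Let $k\ge2$ be an integer and $T\le1/8$. Every trajectory of \eqref{eq:ex1} starting at the origin with $|u|\le1$ satisfies
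$$
z(t)\ge-T^2\int_0^t(4k|a|)^{k+2}v^2\qquad\forall\,t\in[0,T].
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Define
$$
\chi:=\begin{cases}b^2&\text{if }|b|\ge|a|,\\ |b|^{k+2}|a|^{-k}&\text{if }|b|<|a|,\end{cases}
\qquad\qquad\omega:=a^2\chi.
$$
Then $\omega$ is a locally Lipschitz function of $(a,b)$, and $\max(0,b^2-a^2)\le\chi\le b^2$. We claim that, almost everywhere along the trajectory,
\begin{equation}\label{eq:weight}
|\dot\omega|\le\tfrac12\chi+\tfrac12(4k|a|)^{k+2}.
\end{equation}
Note that $|a|\le1/8$. Where $|b|\ge|a|$, we have $|\dot\omega|\le2|a|b^2+2a^2|b|\le\chi/2$. Where $|b|<|a|$, we have
$$
|\dot\omega|\le(k+2)|b|^{k+1}|a|^{2-k}+(k-2)|b|^{k+2}|a|^{1-k}\le2k|b|^{k+1}|a|^{2-k}.
$$
The last quantity is at most $\chi/2$ if $|b|\ge4ka^2$, and at most $\frac12(4k)^{k+2}|a|^{k+4}$ otherwise. This proves \eqref{eq:weight}.

Since $a^2\dot v=r-v$, we have
$$
\frac d{dt}(\omega v^2)=\dot\omega v^2+2\chi v(r-v)\le\dot\omega v^2+\chi r^2-\chi v^2.
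$$
The function $\omega v^2$ is nonnegative and vanishes at time $0$. Integrating and using \eqref{eq:weight}, we obtain
$$
\int_0^t\chi v^2\le2\int_0^tb^2r^2+\int_0^t(4k|a|)^{k+2}v^2.
$$
As $|q|\le T$, it follows that
$$
z(t)\ge\int_0^tb^2r^2-T^2\int_0^t\chi v^2\ge(1-2T^2)\int_0^tb^2r^2-T^2\int_0^t(4k|a|)^{k+2}v^2,
$$
which gives the result.
\end{proof}

\subsection{End of the proof}

For (i), take $k=\lfloor1/(11T)\rfloor\ge2$. Then $4k|a|\le4/11<1/e$ and $|v|\le1$, so Lemma \ref{lem:flat} gives $z\ge-e^{-(k+2)}\ge-e^{-1/(11T)}$.

For (ii), take $k=2N-2$. The perturbation affects only the last coordinate, to which it adds $\int_0^ta^{2N}v^2$. By Lemma \ref{lem:flat}, the perturbed system satisfies
$$
z(t)\ge\bigl(1-T^2(8N)^{2N}\bigr)\int_0^ta^{2N}v^2,
$$
and this is nonnegative for $T\le(8N)^{-N}$. \qed

\section{Proof of Theorem \ref{THMstab}}\label{SECstab}

The proof has three steps. We first construct a system having small loops with negative displacement. We then exhibit a sequence of values which $\max|b|$ cannot take along a trajectory converging to the origin. Finally, we show that a stabilizing feedback would force $\max|b|$ to take one of them.

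\subsection{The system}

Let $\xi=(a,b,s,v)\in\R^3\times\C$, and set
$$
h:=s^2(s-a^2)^2+|v-a^5|^2,\qquad R:=\bigl(\dot a,\ \dot s-a,\ a^2\dot v-iv,\ b-ah\bigr).
$$
We consider the system with state $(\xi,\dot\xi,z)\in\R^{11}$ given by
\begin{equation}\label{eq:ex2}
\ddot\xi=u,\qquad\dot z=z^2+b^2|R|^2-b^{200}.
\end{equation}

\begin{lemma}[Quantized loops]\label{lem:quantized}
The system \eqref{eq:ex2} is STLC.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:quantized}]
Fix $T,\epsilon>0$. A small loop with $a=s=v=0$ and $b\not\equiv0$ has $\dot z=z^2+b^4-b^{200}$, so its displacement is positive.

Now let $\alpha=1/(2\pi N)$ with $N$ a large integer. For $t=T/3+\tau$ and $\tau\in[0,\alpha]$, put
$$
a=\alpha,\qquad s=\alpha\tau,\qquad v=\alpha^5e^{i\tau/\alpha^2},\qquad b=\alpha h.
$$
On this interval $R=0$, and $\xi,\dot\xi,\ddot\xi$ are $O(\alpha)$. Since $e^{i/\alpha}=1$, both $b$ and $\dot b$ vanish at its ends. On the rest of $[0,T]$ we keep $b=0$, and we connect the other coordinates to the origin with controls of size $O(\alpha)$. Along the resulting loop $\dot z=z^2-b^{200}$, with $b\not\equiv0$. Hence $z$ becomes negative and stays so. We conclude by Lemma \ref{lem:loops}.
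\end{proof}

\subsection{Forbidden heights}

For $k\in\N$, we set $W_k:=\frac1{16}\bigl((2k+1)\pi\bigr)^{-9}$.

\begin{lemma}[Cost of a forbidden height]\label{lem:hill}
Let $k$ be large enough and $W:=W_k$. Let $\xi:[0,\infty)\to\R^5$ be a $C^1$ path with $|\xi|,|\dot\xi|\le1/4$ and $b(0)=0$, and suppose that $|b|$ attains its maximum, equal to $W$. Then there is a compact interval $J$ of length at most $2/W$ such that $\int_Jb^2|R|^2\ge W^{90}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:hill}]
All implicit constants below are absolute. Let $|b(t_0)|=W$, and let $J=[t_1,t_2]$ be the connected component of $t_0$ in the set
$$
\bigl\{t\ge0\ \big|\ |t-t_0|\le1/W,\ |b(t)|\ge W^{13}\bigr\}.
$$
Its length satisfies $W\le|J|\le2/W$. Suppose by contradiction that $\int_Jb^2|R|^2<W^{90}$. Then $\int_J|R|^2\le W^{64}$, and so $\int_J|R|\le W^{31}$.

The function $b-ah$ is Lipschitz in time with an absolute constant. Since its integral in absolute value over $J$ is at most $W^{31}$ and $|J|\ge W$, we get
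\begin{equation}\label{eq:bh}
b=ah+O(W^{15})\qquad\text{on }J.
\end{equation}
Put $\alpha:=a(t_0)$. As $h\le1/2$, this gives $|\alpha|\ge W$. Integrating the first three components of $R$, we find that on $J$
\begin{equation}\label{eq:flight}
\begin{gathered}
a=\alpha+O(W^{31}),\qquad s(t)=s(t_1)+\alpha(t-t_1)+O(W^{30}),\\
v(t)=v(t_1)e^{i(t-t_1)/\alpha^2}+O(W^{28}).
\end{gathered}
\end{equation}
For the last estimate, note that the derivative of $ve^{-it/\alpha^2}$ has modulus $\alpha^{-2}|\alpha^2\dot v-iv|$.

Since $|s|\le1/4$ and $|\alpha|\ge W$, we infer from \eqref{eq:flight} that $|J|<1/W$. Together with $b(0)=0$, this forces $|b(t_1)|=|b(t_2)|=W^{13}$. By \eqref{eq:bh} we then have $h=O(W^{12})$ at both ends of $J$, and therefore
\begin{equation}\label{eq:ends}
v(t_j)=\alpha^5+O(W^6),\qquad\operatorname{dist}\bigl(s(t_j),\{0,\alpha^2\}\bigr)=O(W^4),\qquad j=1,2.
\end{equation}
On the other hand, $|s(t_2)-s(t_1)|=|\alpha||J|+O(W^{30})\ge W^2/2$. Hence one of the values $s(t_j)$ is close to $0$ and the other is close to $\alpha^2$. This gives $|\alpha||J|=\alpha^2+O(W^4)$, and so $|J|/\alpha^2=1/|\alpha|+O(W)$. By \eqref{eq:flight} and \eqref{eq:ends} we also have $e^{i|J|/\alpha^2}=1+O(W)$. Consequently
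\begin{equation}\label{eq:integer}
\operatorname{dist}\bigl(1/|\alpha|,2\pi\Z\bigr)=O(W).
\end{equation}

It remains to compare $\alpha$ with $W$. On $J$, the coordinate $s$ sweeps $[0,\alpha^2]$ up to an error $O(W^4)$, and $|v-a^5|=O(|\alpha|^5)$. Thus \eqref{eq:bh} yields
$$
W=\max_J|b|=\frac{|\alpha|^9}{16}\bigl(1+O(\alpha^2)\bigr)+O(W^4),
$$
where the term $O(\alpha^2)$ is nonnegative. It follows that $\alpha=O(W^{1/9})$, and then that
$$
(2k+1)\pi=(16W)^{-1/9}=1/|\alpha|+O(W^{1/9}).
$$
For large $k$ this contradicts \eqref{eq:integer}.
\end{proof}

\subsection{End of the proof}

Suppose that $K$ is a stabilizing feedback for \eqref{eq:ex2}, and let $\delta$ correspond to $\epsilon=1/4$. Let $\mathcal S$ be the set of closed-loop solutions with
$$
\xi(0)=\dot\xi(0)=0,\qquad z(0)\in[0,\delta].
$$
It contains the zero solution. It also contains a solution with $z(0)=\delta$. For this one $b\not\equiv0$, since otherwise $z$ would increase.

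Choose $k$ so large that Lemma \ref{lem:hill} holds and that $W:=W_k$ is smaller than $\sup|b|$ for the latter solution. Then choose $T$ such that $|b(t)|<W$ for all $t\ge T$ and all solutions in $\mathcal S$. The restrictions of these solutions to $[0,T]$ form a connected set (see Appendix \ref{APPfunnel}). On this set the continuous function $\max_{[0,T]}|b|$ takes the value $0$ and a value larger than $W$. Hence some solution in $\mathcal S$ satisfies $\max_{[0,\infty)}|b|=W$.

Along this solution we have
\begin{equation}\label{eq:riccati}
\dot z\ge z^2-W^{200}+b^2|R|^2.
\end{equation}
Since $z(0)\ge0$, it follows that $z\ge-W^{100}$ at all times. At the right end of the interval given by Lemma \ref{lem:hill}, we therefore have
$$
z\ge-W^{100}+W^{90}-2W^{199}>W^{100}.
$$
By \eqref{eq:riccati}, $z$ increases from then on. So it does not tend to $0$, which is a contradiction. \qed

\begin{remark}[Continuous steering]
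We used only that the trajectories form a connected family converging uniformly to the origin. The same argument therefore excludes continuous dynamic feedbacks. It also shows that \eqref{eq:ex2} cannot be steered to the origin in finite time by controls which depend continuously on the initial point and vanish at the origin: it suffices to extend the trajectories by zero. This answers Coron's question in its original form.
\end{remark}

\section{Diophantine equations and singular curves}\label{SECdioph}

\subsection{Paths detecting integer roots}

Fix $p\in\Z[n_1,\dots,n_k]$ of degree at most $d$, with $d\ge1$. Let
$$
\tilde p(w_0,\dots,w_k):=w_0^d\,p(w_1/w_0,\dots,w_k/w_0)
$$
be its homogenization. We use the variables $\xi=(a,w,v)\in\R\times\R^{k+1}\times\C^{k+1}$, and we define
\begin{align*}
R(\xi,\dot\xi)&:=\bigl(a\dot v_j-i(v_j+a)\dot w_j,\ \ w_j\dot a,\ \ v_j\dot a\bigr)_{0\le j\le k},\\
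G(\xi)&:=a^4\Bigl[a^{2d}\bigl(a^2-(w_0-6a)^2\bigr)-|v|^2-\tilde p(w)^2\Bigr].
\end{align*}
Note that $R$ is linear in $\dot\xi$ and that $G\le a^{2d+6}$. If $n=(n_1,\dots,n_k)$ is an integer root of $p$, we set $n_0:=1$.

\begin{lemma}[From roots to paths]\label{lem:rootpath}
Let $n$ be an integer root of $p$. There is a smooth path $\xi^n$, starting at the origin and constant near its ends, such that the following holds for every $\alpha>0$. The function $R$ vanishes along $\alpha\xi^n$. At the final point of this path, $w_j=2\pi\alpha n_j$ and $G=\kappa\alpha^{2d+6}$, where $\kappa:=1-(2\pi-6)^2>1/2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rootpath}]
First move $a$ from $0$ to $1$, with $w=v=0$. Then keep $a=1$ and move each $w_j$ from $0$ to $2\pi n_j$, with $v_j=e^{iw_j}-1$. Along this path $R=0$, and the same holds for its multiples because $R$ is homogeneous. At the final point, $v=0$ and $\tilde p(w)=0$.
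\end{proof}

\begin{lemma}[From paths to roots]\label{lem:pathroot}
There is $\delta\in(0,1/4]$, depending on $p$, with the following property. Let $\xi$ be a Lipschitz path starting at the origin, with $|\xi|\le\delta$, and let $\rho:=\int|R(\xi,\dot\xi)|$. If $G>9\rho^2$ at the final point, then at this point $a\ne0$, and $p$ has an integer root $n$ such that
\begin{equation}\label{eq:round}
|w_j-2\pi an_j|\le\pi|a|^{d+1}\qquad\forall\,j=0,\dots,k.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pathroot}]
Consider the functions
$$
\Phi_j:=a^2\bigl[(v_j+a)e^{-iw_j/a}-a\bigr],
$$
extended by $0$ on $\{a=0\}$. They are locally Lipschitz. Where $a\ne0$ we have
\begin{align*}
\dot\Phi_j&=ae^{-iw_j/a}\bigl[a\dot v_j-i(v_j+a)\dot w_j\bigr]+(\partial_a\Phi_j)\,\dot a,\\
\partial_a\Phi_j&=\bigl[2av_j+iw_j(v_j+a)\bigr]e^{-iw_j/a}+3a^2\bigl(e^{-iw_j/a}-1\bigr).
\end{align*}
Since $|e^{-iw_j/a}-1|\le|w_j/a|$ and $|\xi|\le1/4$, we get $|\partial_a\Phi_j|\le2(|v_j|+|w_j|)$. Hence $|\dot\Phi_j|\le3|R|$. At almost every time when $a=0$, we have $\dot\Phi_j=0$. So $|\Phi_j|\le3\rho$ at the final point.

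Assume that $G>9\rho^2$ there. Then $a\ne0$, and
$$
5<w_0/a<7,\qquad|v_j|<|a|^{d+1},\qquad|\tilde p(w)|<|a|^{d+1},\qquad|\Phi_j|<|a|^{d+3}.
$$
The bounds on $v_j$ and $\Phi_j$ give $|e^{-iw_j/a}-1|<2|a|^d$. Thus \eqref{eq:round} holds for some integers $n_j$, and the bound on $w_0/a$ forces $n_0=1$. As $\tilde p$ is Lipschitz on $[-1,1]^{k+1}$, we obtain
$$
|2\pi a|^d\,|p(n)|=|\tilde p(2\pi an_0,\dots,2\pi an_k)|\le C|a|^{d+1},
$$
with $C$ depending only on $p$. If $\delta$ is small, the integer $p(n)$ must be zero.
\end{proof}

In the rest of this section, $p=p(\nu,\cdot)$ is the universal polynomial of Appendix \ref{APPdioph}. The integers $k$ and $d$ do not depend on $\nu$, and $E_\nu$ is the set of first coordinates of the integer roots of $p$. Constants are allowed to depend on $\nu$.

\subsection{Proof of Theorem \ref{THMdec}}

We add two real variables $c$ and $q$, and consider the system
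\begin{equation}\label{eq:ex3}
\begin{gathered}
\ddot\xi=u,\qquad\dot c=u',\qquad\dot q=u'',\qquad\dot z=|R(\xi,\dot\xi)|^2-q^2H,\\
\text{where}\qquad H:=G(\xi)-a^4(w_0-cw_1)^2.
\end{gathered}
\end{equation}
It is of the form \eqref{eq:model}, with integer coefficients.

Assume first that $E_\nu$ is infinite, and fix $T,\epsilon>0$. A small loop with $q=0$ and $R\not\equiv0$ has positive displacement. To get a negative one, choose a root $n$ with $n_1$ large, and then $\alpha>0$ small. Keeping $q=0$, move $c$ to $1/n_1$ and move $\xi$ along $\alpha\xi^n$. At the final point $H=\kappa\alpha^{2d+6}>0$. Let $q$ make a small excursion, and then bring $\xi$ and $c$ back along the same path. This can be done in time $T$ with controls bounded by $\epsilon$. Since $R\equiv0$, the displacement is negative. By Lemma \ref{lem:loops}, the system is STLC.

Assume now that $E_\nu$ is finite. Consider a trajectory starting at the origin, with controls bounded by $1$, on a short interval $[0,T]$. Put $\rho(t):=\int_0^t|R|$. Suppose that $H>9\rho^2$ at some time. Then $G>9\rho^2$ and $|w_0-cw_1|<|a|^{d+1}$. Lemma \ref{lem:pathroot} provides a root $n$ with
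$$
|2\pi a|\,|1-cn_1|\le(2\pi+1)|a|^{d+1}.
$$
Hence $|cn_1|\ge1/2$, and so $n_1\ge1/(2T)$. This is impossible if $T$ is small. Therefore $H\le9\rho^2$ at all times. Since $|q|\le T$ and $\rho(t)^2\le T\int_0^t|R|^2$, we conclude that
$$
z(t)\ge(1-9T^4)\int_0^t|R|^2\ge0.
$$
So the system is not STLC. The last assertion of the theorem follows from Appendix \ref{APPdioph}. \qed

\subsection{Proof of Theorem \ref{THMmin}}

Set $L:=2d+7$. Let $\zeta=(\xi,q,s)\in\R^l$, where $q$ and $s$ are real variables and $l=3k+6$. We work on the space with coordinates
$$
(t,\zeta_0,\zeta_1,\dots,\zeta_{L+1},z)\in\R\times(\R^l)^{L+2}\times\R.
$$
Here $\zeta_0=\zeta$, and $\zeta_i=(\xi_i,q_i,s_i)$ plays the role of its $i$-th derivative. Define
\begin{gather*}
P:=\Bigl(R(\xi,\xi_1),\ \ q\bigl(G(\xi)-s^2-q^{L-1}\bigr)\Bigr),\\
D:=\partial_t+\sum_{i=0}^L\zeta_{i+1}\cdot\partial_{\zeta_i}+|P|^2\partial_z,
\end{gather*}
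and take as orthonormal frame
$$
X^0:=(1+q+q^2)D,\qquad X^j:=\partial/\partial\zeta_{L+1}^j,\qquad j=1,\dots,l.
$$

Let us check the H\"ormander condition. Since $1+q+q^2>0$, we may replace $X^0$ by $D$. Successive brackets of $X^j$ with $D$ give the fields $\partial/\partial\zeta^j_i$ for $i\ge1$, and then
$$
Z^j:=\frac\partial{\partial\zeta_0^j}+\frac{\partial|P|^2}{\partial\zeta_1^j}\,\partial_z.
$$
For the index $j$ corresponding to $a$, the bracket of $\partial/\partial\zeta_1^j$ with $Z^j$ is $2(|w|^2+|v|^2)\partial_z$. Two further brackets with the field $Z^{j'}$ corresponding to $w_0$ give $4\partial_z$. So the distribution is totally nonholonomic.

The $t$-axis is horizontal, and $t$ is its arc length. It is singular of corank one, as in Section \ref{SECmodel}. The structure is invariant under translations in $t$, so it suffices to study the segments $[0,T]$.\\

\noindent{\bf First case:} $E_\nu$ is not empty.\\
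Let $n$ be a root, and fix $T>0$. For $\alpha>0$ we define a smooth function $\zeta(t)$ with compact support in $(0,T)$. The component $\xi$ follows $\alpha\xi^n$, rests at its final point during an interval $I$, and returns along the same path. Choose nonzero smooth functions $\phi,\psi$ with values in $[0,1]$, supported in $I$, such that $\psi=1$ on the support of $\phi$. Put
$$
q:=\alpha\phi/2,\qquad s:=\alpha^{d+3}\psi\sqrt{\kappa-(\phi/2)^{L-1}}.
$$
By Lemma \ref{lem:rootpath}, $P$ vanishes along the path $t\mapsto(t,\zeta,\dot\zeta,\dots,\zeta^{(L+1)},0)$. This path is therefore horizontal, and it has the same end points as the segment $[0,T]$. All derivatives of $\zeta$ are $O(\alpha)$, so its length is
$$
\int_0^T\Bigl((1+q+q^2)^{-2}+|\zeta^{(L+2)}|^2\Bigr)^{1/2}dt=T-\frac\alpha2\int_0^T\phi+O(\alpha^2).
$$
This is smaller than $T$ for small $\alpha$, which proves (ii).\\

\noindent{\bf Second case:} $E_\nu$ is empty.\\
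A competitor may move backwards in $t$, and then $z$ decreases. The next lemma shows that it gains very little by doing so.

\begin{lemma}[Almost monotone paths]\label{lem:monotone}
There are constants $\Lambda,C>0$ with the following property. Let $\gamma$ be a horizontal path in the unit ball, with the same value of $z$ at both ends. Suppose that along $\gamma$ the coordinate $t$ has increment $T$ and negative variation at most $\eta$, with $2\Lambda\eta<T$. Then $|P|\le C\eta^L$ along $\gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:monotone}]
We may assume that $\eta>0$, the case $\eta=0$ following by a limit. Let $S$ be the maximum of $|P|$ along $\gamma$. Suppose it is attained at the parameter $\sigma_0$, and let $t_0$ be the corresponding value of $t$. Since $\int_\gamma|P|^2dt=0$, we have
\begin{equation}\label{eq:upper}
\int_\gamma|P|^2|dt|\le2\eta S^2.
\end{equation}
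Let $\Lambda\ge4$. There is an interval of parameters $I$, with end point $\sigma_0$, on which the total variation of $t$ is $\Lambda\eta$. Its image under $t$ contains an interval with end point $t_0$ and length $(\Lambda-2)\eta\ge\Lambda\eta/2$.

For $i<L$, the function $D^iP$ does not depend on $\zeta_{L+1}$. Hence $d(D^iP)=D^{i+1}P\,dt$ along $\gamma$. Integrating $L$ times, we get on $I$
$$
|P-\Pi(t)|\le C(\Lambda\eta)^L,\qquad\Pi(t):=\sum_{i<L}D^iP(\gamma(\sigma_0))\frac{(t-t_0)^i}{i!}.
$$
Norms on the polynomials of degree less than $L$ are all equivalent. So there is $c_L>0$ such that the integral of $|\Pi|^2$ over an interval with end point $t_0$ is at least $c_L|\Pi(t_0)|^2=c_LS^2$ times its length. Therefore
$$
\int_I|P|^2|dt|\ge\tfrac14c_L\Lambda\eta S^2-C^2(\Lambda\eta)^{2L+1}.
$$
We choose $\Lambda$ with $c_L\Lambda\ge12$. Comparing with \eqref{eq:upper} gives $S^2\le C^2\Lambda^{2L+1}\eta^{2L}$.
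\end{proof}

Let $T$ be small, and let $\gamma$ be a horizontal path of length at most $T$ joining the ends of the segment $[0,T]$. It stays in a Euclidean ball of radius $O(T)$. Let $Q$ be the maximum of $|q|$ along $\gamma$, and let $\eta$ be the negative variation of $t$. The total variation of $t$ is $T+2\eta$, so
\begin{equation}\label{eq:length}
T\ge{\rm length}(\gamma)\ge\frac{T+2\eta}{1+2Q}.
\end{equation}
Hence $\eta\le TQ$. Since $Q=O(T)$, Lemma \ref{lem:monotone} applies and gives $|P|\le C\eta^L$.

Along $\gamma$ we have $d\xi=\xi_1\,dt$. Thus
$$
\int|R(\xi,\dot\xi)|=\int_\gamma|R(\xi,\xi_1)|\,|dt|\le C\eta^L.
$$
The polynomial $p$ has no integer root. So Lemma \ref{lem:pathroot}, applied to the initial arcs of $\gamma$, shows that $G\le C\eta^{2L}$ along $\gamma$. At a point where $|q|=Q$, the last component of $P$ now gives, since $L-1$ is even,
$$
Q^L\le Q\,(Q^{L-1}+s^2)\le|P|+QG\le C\eta^L.
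$$
Therefore $Q\le C\eta\le CTQ$, with $C$ independent of $T$ and $\gamma$. For small $T$ this forces $Q=0$, and \eqref{eq:length} shows that $\gamma$ has length $T$. This proves (i). The last assertion of the theorem follows from Appendix \ref{APPdioph}. \qed

\appendix

\section{Finite families of vector fields}\label{APPfamilies}

In \cite{Agrachev}, a finite family of analytic vector fields is called STLC if the set $A_T$ of points reached from the origin in time less than $T$, by following these fields successively, is a neighborhood of the origin for every $T>0$. To the system \eqref{eq:system} we associate the family
$$
\mathcal F:=\{f_0\pm f_1\pm\dots\pm f_m\}.
$$
Clearly $A_T\subset\mathcal A_T$, so the bounds (i) and (ii) of Theorem \ref{THMjet} pass to $\mathcal F$.

Conversely, assume that \eqref{eq:system} is STLC. Then $\mathcal F$ is bracket generating near the origin, by Nagano's theorem. Trajectories with $|u|\le1$ are uniform limits of trajectories of $\mathcal F$, so $A_{T/2}$ is dense in a small open neighborhood $U$ of the origin. Let $x\in U$. By Krener's theorem applied to $-\mathcal F$, the set of points which $\mathcal F$ steers to $x$ in time less than $T/2$ contains a nonempty open subset of $U$. This subset meets $A_{T/2}$, and hence $x\in A_T$. So $\mathcal F$ is STLC. The theorems used here can be found in \cite[Chapters 2 and 3]{Jurdjevic}.

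\section{Solution sets of continuous differential equations}\label{APPfunnel}

Let $f$ be continuous on $[0,T]\times\R^n$, and let $Z\subset\R^n$ be compact and connected. Assume that all solutions of $\dot x=f(t,x)$ with $x(0)\in Z$ extend to $[0,T]$ and stay in a fixed compact set. Then they form a compact connected subset of $C^0([0,T],\R^n)$. When $Z$ is a point, this is the Kneser--Hukuhara theorem. The general case follows because the solution set depends upper semicontinuously on the initial point. See \cite[Chapter 2]{AC}.

Suppose now that $f$ is periodic in time, and that the origin is stable and locally attractive. The solutions starting in a small closed ball form a compact set for locally uniform convergence. Each of them lies in any given open neighborhood of the origin at some multiple of the period, and by compactness this multiple can be bounded uniformly. By stability and periodicity, the solutions therefore converge to the origin uniformly.

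\section{Diophantine sets}\label{APPdioph}

Let $E_\nu\subset\N$ be the set of inputs on which the $\nu$-th Turing machine halts. The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Matiyasevich} states that every recursively enumerable set of tuples of natural numbers is Diophantine. We apply it to $\{(\nu,n_1)\mid n_1\in E_\nu\}$ and write natural numbers as sums of four squares. This gives a polynomial $p\in\Z[\nu,n_1,\dots,n_k]$ such that
$$
E_\nu=\bigl\{n_1\in\Z\ \big|\ \exists\,n_2,\dots,n_k\in\Z,\ \ p(\nu,n_1,\dots,n_k)=0\bigr\}\qquad\forall\,\nu\in\N.
$$
The set of $\nu$ for which $E_\nu$ is empty is not recursive. The set of $\nu$ for which $E_\nu$ is infinite is $\Pi^0_2$-complete, so neither it nor its complement is recursively enumerable. See \cite[Chapter IV]{Soare}.

\end{document}
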